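\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\St}{\mathbb{S}^2}
\newcommand{\rp}{\mathbb{R}P^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Burnside problem for the homeomorphism groups of the real projective plane and the Klein bottle}
\author{Claude}
\date{Autonomous unpublished manuscript}
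\maketitle

\begin{abstract}
\noindent
We prove that a finitely generated periodic group of homeomorphisms of the $2$-sphere is finite as soon as one of its elements reverses orientation. It follows that the Burnside problem has a positive answer for the homeomorphism groups of the real projective plane and of the Klein bottle, and hence for that of every compact non-orientable surface. We make no assumption on regularity, on invariant measures or on the orders of the elements. The proof associates a sign to each lift of an orientation-reversing homeomorphism to a double covering. We show that this sign obeys a weak form of the trace identity of $\mathrm{SU}(2)$, and we use Poisson boundaries to pass from this identity to a linear representation.
\end{abstract}

\section{Introduction}\label{sec:intro}

A group is \emph{periodic} if each of its elements has finite order. The \emph{Burnside problem} for a given group asks whether all of its finitely generated periodic subgroups are finite. The answer is positive for $\mathrm{GL}(n,\C)$ by a theorem of Schur~\cite{Sc}, and for the homeomorphism group of the circle by a theorem of H\"older, but it is negative in general~\cite{Go}. In this paper, we consider the group $\Homeo(M)$ of homeomorphisms of a compact, connected surface $M$. The following result is due to Guelman and Liousse in the orientable case, and to Seo in general.

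\begin{thm}[\cite{GL2,Se}]\label{th:hyp}
Let $M$ be a closed, connected surface of negative Euler characteristic. Then every finitely generated periodic subgroup of $\Homeo(M)$ is finite.
\end{thm}

The proofs use the fact that the identity component of $\Homeo(M)$ is torsion free. This fails for the sphere $\St$, the torus, the projective plane $\rp$ and the Klein bottle, and the results in the literature for these surfaces require extra hypotheses. A finitely generated periodic group of homeomorphisms of the torus is finite if it preserves a probability measure or is a $2$-group~\cite{GL1}. On $\St$, such a group is finite if it consists of $C^1$ diffeomorphisms and has a finite orbit~\cite{GL2}, if it has bounded exponent and consists of smooth area-preserving diffeomorphisms~\cite{HKR}, or if it is a $2$-group of bounded exponent~\cite{Co}. The paper~\cite{Co} also treats area-preserving groups of bounded exponent that have an element of even order. Seo conjectured that the answer is positive for all four surfaces, and pointed out that the cases of $\rp$ and the Klein bottle were open~\cite{Se}. We settle these two cases by means of the following theorem.

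\begin{thm}\label{th:main}
Let $G$ be a finitely generated periodic subgroup of $\Homeo(\St)$ that contains an orientation-reversing element. Then $G$ is finite.
\end{thm}

\begin{cor}\label{cor:rp2}\mbox{}
\begin{enumerate}[(a)]
\item Every finitely generated periodic subgroup of $\Homeo(\rp)$ is finite, and is conjugate to a subgroup of $\mathrm{SO}(3)$.
\item Every infinite periodic subgroup of $\Homeo(\rp)$ is isomorphic to a subgroup of the generalised dihedral group $(\mathbb{Q}/\Z)\rtimes\Z_2$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:nonor}
Let $M$ be a compact, connected, non-orientable surface, with or without boundary. Then every finitely generated periodic subgroup of $\Homeo(M)$ is finite.
\end{cor}

We do not settle the problem for arbitrary groups of orientation-preserving homeomorphisms of $\St$, and we do not consider the torus.

The proof of Theorem~\ref{th:main} has a topological part and a group-theoretic part. To describe them, let $\Gamma$ be a countable group, and let $\Lambda=\Gamma\times\Gamma$. We define an action of $\Lambda$ and an involution $J$ on the compact space $\{-1,0,1\}^{\Gamma}$ by:
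\[
((g,h)x)(w)=x(g^{-1}wh)\quad\text{and}\quad (Jx)(w)=x(w^{-1}).
\]
Note that $J(g,h)J=(h,g)$.

\begin{defn}\label{def:sign}
A \emph{sign system} on $\Gamma$ consists of a non-empty closed subset $X$ of $\{-1,0,1\}^{\Gamma}$ that is invariant under $\Lambda$ and $J$, and a function $\chi\colon\Gamma\to\{-1,1\}$, such that:
\begin{enumerate}[(S1)]
\item $x(w)+x(w^{-1})=\chi(w)\,x(1)\,\lvert x(w)+x(w^{-1})\rvert$ for all $x\in X$ and $w\in\Gamma$.
\item every non-trivial subgroup of $\Gamma$ has an element $w$ for which $\chi(w)=-1$.
\item the zero function does not belong to $X$.
\end{enumerate}
\end{defn}

Condition~(S1) is modelled on d'Alembert's equation $\operatorname{tr}(vw)+\operatorname{tr}(vw^{-1})=\operatorname{tr}(v)\operatorname{tr}(w)$ in $\mathrm{SU}(2)$, with $x(w)$ playing the r\^ole of the sign of $\operatorname{tr}(vw)$. On a compact group, the non-zero continuous solutions of the exact equation come from representations in $\mathrm{SU}(2)$, see for example~\cite{Ya}. The topological part of the proof shows that, outside a trivial case, a double covering of the orientation-preserving subgroup of $G$ admits a sign system. The group-theoretic part is the following result.

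\begin{thm}\label{th:sign}
A finitely generated periodic group that admits a sign system is finite.
\end{thm}

The main difficulty is that no invariant measure is available. We work instead over the Poisson boundary, and make repeated use of its relative isometric ergodicity. This property is due to Bader and Furman~\cite{BF}, and extends a theorem of Kaimanovich~\cite{Ka}. A Perron--Frobenius argument turns~(S1) into a finite-dimensional vector bundle over the boundary. We then show that either the holonomy of this bundle is trivial, in which case Schur's theorem applies, or some element maps a set strictly inside itself, and so has infinite order. This last dichotomy is in the spirit of Margulis' alternative for the circle~\cite{Ma}.

The rest of the paper is organised as follows. Section~\ref{sec:prelim} contains the background material, and Section~\ref{sec:top} the topological part of the proof. In Section~\ref{sec:eigen}, we construct the Perron--Frobenius eigenfunction, and in Section~\ref{sec:bundle} we analyse the associated bundle. Theorem~\ref{th:sign} is proved in Section~\ref{sec:finite}. In Section~\ref{sec:surfaces}, we deduce Theorem~\ref{th:main} and its corollaries.

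\section{Preliminaries}\label{sec:prelim}

We shall use the following classical results. A subgroup of finite index of a finitely generated group is finitely generated. A finitely generated periodic subgroup of $\mathrm{GL}(n,\C)$ is finite~\cite{Sc}. By the theorem of Ker\'ekj\'art\'o and Eilenberg, every finite subgroup of $\Homeo(\St)$ is conjugate to a subgroup of $\mathrm{O}(3)$~\cite{CK,Ko}. The conjugating map may be taken to preserve orientation, since the antipodal map is central in $\mathrm{O}(3)$.

Let $\Gamma$ be a finitely generated group. Let $m$ be a symmetric probability measure on $\Gamma$ whose support is finite, contains $1$ and generates $\Gamma$. A probability measure $\nu$ on a $\Gamma$-space is \emph{stationary} if $\nu=\sum_g m(g)\,g\nu$. In this case, for every $g\in\Gamma$, the measure $g\nu$ is equivalent to $\nu$ and has bounded density. Stationary measures exist on every non-empty compact $\Gamma$-space. Let $g_n$ be the product of the first $n$ terms of a sequence of independent random elements of law $m$, and let $(B,\beta)$ be the Poisson boundary of this random walk. It is a standard Borel $\Gamma$-space, the measure $\beta$ is stationary, and the following properties hold, see~\cite{Fu,BS}.
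\begin{enumerate}[(B1)]
\item There is a random point $\xi_\infty\in B$ of law $\beta$ such that for every Borel subset $D$ of $B$, we have $g_n\beta(D)\to 1_D(\xi_\infty)$ almost surely.
\item Every stationary measure $\nu$ on a compact metrisable $\Gamma$-space may be written as $\int\nu_\xi\,d\beta(\xi)$ for an essentially unique measurable family of probability measures satisfying $\nu_{g\xi}=g\nu_\xi$. Conversely, the integral of such a family is stationary.
\item The Poisson boundary of $(\Lambda,m\times m)$ is $P=B\times B$, equipped with $\beta\times\beta$.
\end{enumerate}
We write $dp$ for integration over $P$. From now on, identities between measurable objects, and inclusions between measurable sets, are understood to hold almost everywhere.

Part~(a) of the next lemma is the form of relative isometric ergodicity~\cite{BF} that we need. We include the short proofs of both parts.

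\begin{lem}\label{lem:erg}\mbox{}
\begin{enumerate}[(a)]
\item Let $\delta\colon B^3\to[0,\infty)$ be measurable and $\Gamma$-invariant. Suppose that for almost every $\xi$, we have $\delta(\xi,\eta,\eta')=\operatorname{dist}(\phi_\xi(\eta),\phi_\xi(\eta'))$, where $\phi_\xi$ is a measurable map from $B$ to a separable metric space. Then $\delta=0$. In particular, the diagonal action of $\Gamma$ on $B\times B$ is ergodic.
\item Let $D,E\subset B$ be of positive measure, and let $\varepsilon>0$. Then there exists $g\in\Gamma$ such that $g\beta(D)>1-\varepsilon$ and $g^{-1}\beta(E)>1-\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We may truncate $\delta$ at $1$. Since $m$ is symmetric, stationarity and invariance give:
\[
\int\delta\,d\beta^3=\EE\int\delta\,d(g_n^{-1}\beta\times\beta\times\beta)=\int\EE\left[\iint\delta(\xi,\cdot,\cdot)\,d(g_n\beta\times g_n\beta)\right]d\beta(\xi).
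\]
Fix $\xi$, and partition $B$ into countably many Borel sets whose images under $\phi_\xi$ have diameter at most $\varepsilon$. By~(B1), almost surely the $g_n\beta$-measure of one of these sets tends to $1$. As $\varepsilon$ is arbitrary, the term in brackets tends to $0$ almost surely. So $\delta=0$ by dominated convergence. Applying this to each of the two variables shows that an invariant real function on $B\times B$ is constant.

(b) Let $(h_n)$ be an independent copy of $(g_n)$, with limit point $\eta_\infty$. The random variable $Z_n=g_nh_n^{-1}\beta(D)$ takes values in $[0,1]$, and its conditional expectation given $g_n$ is $Z_n'=g_n\beta(D)$. Hence $\EE\lvert Z_n-Z_n'\rvert\le 2\,\EE[Z_n'(1-Z_n')]$, and by~(B1), $Z_n\to 1_D(\xi_\infty)$ in $L^1$. Similarly, $h_ng_n^{-1}\beta(E)\to 1_E(\eta_\infty)$ in $L^1$. Both limits are equal to $1$ with probability $\beta(D)\beta(E)>0$, so we may take $g$ to be a suitable value of $g_nh_n^{-1}$.
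\end{proof}

By~(B3), Lemma~\ref{lem:erg} also holds for the action of $\Lambda$ on $P$. We shall use part~(a) in the following way. If a function of $(\xi,\eta)$ takes values in a separable metric space attached to $\xi$, and is equivariant with respect to isometries between these spaces, then it does not depend on $\eta$.

\section{The sign of an orientation-reversing homeomorphism of $\St$}\label{sec:top}

In this section, we define the sign and prove that it satisfies the identity~(S1).

Let $\mathcal M_{\pm}$ be the space of continuous self-maps of $\St$ of degree $\pm1$, with the uniform topology, and let $\iota$ be the antipodal map. The inclusion $\mathrm{SO}(3)\subset\mathcal M_+$ induces an isomorphism of fundamental groups. Indeed, both spaces fibre over $\St$ by evaluation, and the map $\pi_1(\mathrm{SO}(2))\to\pi_3(\St)$ induced on the fibres sends a generator to the Hopf class. Thus $\pi_1(\mathcal M_\pm)\cong\Z_2$.

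Let $\widetilde{\mathcal M}$ be the space of homotopy classes, relative to the endpoints, of paths in $\mathcal M_+\cup\mathcal M_-$ that start at the identity or at $\iota$. Pointwise composition makes it into a topological monoid, and the endpoint map is both a homomorphism and a double covering. The preimage of $\mathrm{O}(3)$ is $\mathbb S^3\times\ang{j}$, where $\mathbb S^3$ is the group of unit quaternions and $j$, which is of order $2$, is the constant path at $\iota$. The quaternion $-1$ is central in $\widetilde{\mathcal M}$, and acts as the deck transformation. The preimage of $\Homeo(\St)$ is a group $\mathcal G=\mathcal G_+\sqcup\mathcal G_-$, where the index records the degree. The subgroup $\mathcal G_+$ is path connected, because its image is path connected and it contains $\mathbb S^3$. Every element of $\mathcal G$ of finite order is conjugate, by an element of $\mathcal G_+$, to an element of $\mathbb S^3\times\ang{j}$.

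The set of maps without fixed points is open in $\mathcal M_-$. It contracts to $\iota$, as one sees by moving the image of each point $y$ to $-y$ along the shortest geodesic. So its preimage in $\widetilde{\mathcal M}$ has two components. For $u\in\widetilde{\mathcal M}$ of degree $-1$, we set $s(u)=1$ on the component that contains $j$, $s(u)=-1$ on the other component, and $s(u)=0$ if the image of $u$ has a fixed point. The function $s$ is locally constant where it is non zero, and:
\begin{equation}\label{eq:s}
s(-u)=-s(u),\qquad s(huh^{-1})=s(u),\qquad s(j\omega)=\sgn\re\omega
\end{equation}
for all $h\in\mathcal G_+$ and $\omega\in\mathbb S^3$. The second equality follows from the connectedness of $\mathcal G_+$. The third holds because $j\omega$ has a fixed point precisely when $\re\omega=0$. Consequently:
\begin{equation}\label{eq:sinv}
\text{if $u\in\mathcal G_-$ has finite order, then $s(u^{-1})=s(u)$, and $u^{-1}=-u$ if $s(u)=0$.}
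\end{equation}

The following lemma is the place where the topology of the sphere is used in an essential way.

\begin{lem}\label{lem:unimodal}
Let $u\in\mathcal G_-$, and let $\omega_t=\cos t+\mathbf n\sin t$, where $\mathbf n$ is a purely imaginary unit quaternion. If $t_1<t_2<t_3<t_1+\pi$, then the triple $(s(\omega_{t_i}u))_{i=1,2,3}$ is different from $\pm(1,-1,1)$.
\end{lem}

\begin{proof}
Suppose that the triple is equal to $\pm(1,-1,1)$. Identify $\St$ with $\C\cup\{\infty\}$ in such a way that $\omega_t$ acts by $\zeta\mapsto e^{-2it}\zeta$. Since $\omega_{t_1}u$ has no fixed point, $u$ fixes neither $0$ nor $\infty$. So $f(\zeta)=u(\zeta)/\zeta$ defines a continuous self-map of $\St$ for which $f(0)=\infty$ and $f(\infty)=0$. Further, $\omega_tu$ has a fixed point if and only if $f$ takes the value $e^{2it}$.

Our assumption is stable under small perturbations of $u$. Approximating $u$ by a diffeomorphism, and then multiplying it by a suitable real number close to $1$, we may suppose that $1$ is a regular value of $\lvert f\rvert$. For $i=1,2$, let $I_i=\{e^{2it}\mid t_i\le t\le t_{i+1}\}$ and $Z_i=f^{-1}(I_i)$. The map $f$ omits the endpoints of these arcs. So $Z_1$ and $Z_2$ are disjoint, and each is a finite union of disjoint circles in $\C^*$.

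We claim that $Z_i$ separates $0$ from $\infty$. Suppose not. Let $\varphi$ be a M\"obius transformation that sends $I_i$ to $[-\infty,0]$. Since $\varphi\circ f$ omits $0$ and $\infty$, we may write $\varphi\circ f=\exp F$, where $F\colon\St\to\C$ is continuous and $\lvert\im F(0)\rvert<\pi$. Along a path from $0$ to $\infty$ that avoids $Z_i$, the function $\im F$ never takes the values $\pm\pi$, and hence $\lvert\im F(\infty)\rvert<\pi$. Choose $\rho<\pi$ larger than $\lvert\im F(0)\rvert$ and $\lvert\im F(\infty)\rvert$. Let $(F_\lambda)_{0\le\lambda\le1}$ be the linear homotopy from $F$ to the function obtained by truncating $\im F$ to the interval $[-\rho,\rho]$. The maps
\[
u_\lambda(\zeta)=\zeta\cdot\varphi^{-1}(\exp F_\lambda(\zeta))
\]
coincide with $u$ near $0$ and $\infty$. They thus form a path in $\mathcal M_-$, which we lift to a path starting at $u$. For all $\lambda$, the maps $\omega_{t_i}u_\lambda$ and $\omega_{t_{i+1}}u_\lambda$ have no fixed point, and neither does $\omega_tu_1$ for $t_i\le t\le t_{i+1}$. Hence $s(\omega_{t_i}u)=s(\omega_{t_{i+1}}u)$. This contradiction proves the claim.

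For $i=1,2$, let $C_i$ be a component of $Z_i$ that separates $0$ from $\infty$, oriented so as to have winding number $1$ about $0$. Since $f(C_i)\subset I_i$, the Jordan curve $u(C_i)$ lies in $\C^*$ and also has winding number $1$ about $0$. As $u$ reverses orientation, it sends the side of $C_i$ that contains $0$ to the side of $u(C_i)$ that contains $\infty$. One of the two circles lies inside the other, and by symmetry we may suppose that $C_1$ lies inside $C_2$. Then $u(C_2)$ lies inside $u(C_1)$, and therefore:
\[
\max_{C_1}\lvert\zeta\rvert<\max_{C_2}\lvert\zeta\rvert\quad\text{and}\quad\max_{C_2}\lvert u(\zeta)\rvert<\max_{C_1}\lvert u(\zeta)\rvert.
\]
This is impossible, because $\lvert u(\zeta)\rvert=\lvert\zeta\rvert$ on $C_1\cup C_2$.
\end{proof}

If $w\in\mathcal G_+$ has finite order, we set $\chi(w)=-1$ if $w$ is conjugate in $\mathcal G_+$ to a quaternion of negative real part, and $\chi(w)=1$ otherwise.

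\begin{prop}\label{prop:dalembert}
Let $v\in\mathcal G_-$ and $w\in\mathcal G_+$ generate a periodic group. Then:
\[
s(vw)+s(vw^{-1})=\chi(w)\,s(v)\,\lvert s(vw)+s(vw^{-1})\rvert.
\]
\end{prop}

\begin{proof}
Conjugating $v$ and $w$, we may suppose that $\chi(w)w=\omega_t$, where $0\le t\le\pi/2$. By~\eqref{eq:s}, it suffices to show that $\Sigma=s(v\omega_t)+s(v\omega_{-t})$ satisfies $\Sigma=s(v)\lvert\Sigma\rvert$. This is clear if $t=0$, and if $t=\pi/2$ then $\Sigma=0$. If $s(v)=0$, then~\eqref{eq:s} and~\eqref{eq:sinv} give $s(v\omega_{-t})=s(v^{-1}\omega_t)=-s(v\omega_t)$, and once more $\Sigma=0$.

So suppose that $0<t<\pi/2$ and, replacing $v$ by $-v$ if necessary, that $s(v)=1$. Assume that $\Sigma<0$. Up to changing the sign of $\mathbf n$, we have $s(v\omega_{-t})=-1$ and $s(v\omega_t)\in\{0,-1\}$. If $s(v\omega_t)=0$, then $v\omega_t$ is conjugate to some $j\omega$ with $\re\omega=0$, and so is a limit of elements of $\mathcal G_-$ of sign $-1$. In both cases, there thus exists $u\in\mathcal G_-$, equal or close to $v$, such that $s(u\omega_{-t})=s(u\omega_t)=-1$ and $s(u)=1$. By~\eqref{eq:s}, this contradicts Lemma~\ref{lem:unimodal}.
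\end{proof}

\section{Construction of a positive eigenfunction}\label{sec:eigen}

In Sections~\ref{sec:eigen}--\ref{sec:finite}, $\Gamma$ is a finitely generated periodic group with a sign system $(X,\chi)$. Theorem~\ref{th:sign} is clear for Abelian groups, so we suppose that $\Gamma$ is non Abelian. All Hilbert spaces are real. Conditions~(S1) and~(S2) imply the following statement:
\begin{equation}\label{eq:nonconst}
\text{if $x\in X$ and $c\in\Gamma$ satisfy $x(c^k)=x(1)\neq0$ for all $k\in\Z$, then $c=1$.}
\end{equation}

Since $J$ exchanges the two factors of $\Lambda$, the $J$-invariant $(m\times m)$-stationary measures on $X$ form a non-empty compact convex set. Let $\nu$ be one of its extreme points. Write $\nu=\int\nu_p\,dp$ as in~(B2), and let $\widetilde\nu=\int\delta_p\times\nu_p\,dp$, which is a measure on $P\times X$.

\begin{lem}\label{lem:two}
A $\Lambda$-invariant measurable map from $(P\times X,\widetilde\nu)$ to a standard Borel space takes at most two values.
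\end{lem}

\begin{proof}
By the uniqueness in~(B2), the involution $(\xi,\eta,x)\mapsto(\eta,\xi,Jx)$ preserves $\widetilde\nu$. Let $E$ be a set that is invariant under $\Lambda$ and under this involution, with fibres $E_p\subset X$. By ergodicity, $\nu_p(E_p)$ is equal to a constant $c$. Suppose that $0<c<1$. Integrating the normalised restrictions of $\nu_p$ to $E_p$ and to its complement expresses $\nu$ as a convex combination of two $J$-invariant stationary measures. Both are equal to $\nu$, so $c^{-1}1_{E_p}\nu_p=\nu_p$ by~(B2), which is absurd. Hence $c\in\{0,1\}$. It follows that every $\Lambda$-invariant set of positive measure has measure at least $1/2$.
\end{proof}

For $w\in\Gamma$, define $f_w\in L^\infty(X,\nu)$ by $f_w(x)=x(w)$. For the natural action on functions, we have $(g,h)f_w=f_{gwh^{-1}}$ and $Jf_w=f_{w^{-1}}$. Let $Y$ be the weak-$*$ closure of $\{f_w\mid w\in\Gamma\}$ in $L^\infty(X,\nu)$. It is a compact metrisable space on which $\Lambda$ and $J$ act continuously. Let:
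\[
\mathcal C=\{\psi\in L^2(X,\nu)\mid J\psi=\psi\text{ and }\psi=f_1\lvert\psi\rvert\}.
\]
This is a closed convex cone that contains $f_1$. The product of any two of its elements is a non-negative function, and $\ang{\psi,f_1}=\norm{\psi}_1$ for all $\psi\in\mathcal C$. By~(S1), we have $f_w+Jf_w\in\chi(w)\,\mathcal C$. Since $\mathcal C$ is weakly closed, it follows that:
\begin{equation}\label{eq:cone}
F+JF\in\mathcal C\cup(-\mathcal C)\quad\text{for all $F\in Y$.}
\end{equation}

\begin{lem}\label{lem:nonzero}
For every $F\in Y$, there exists $\gamma\in\Lambda$ such that $\gamma F+J\gamma F\neq0$.
\end{lem}

\begin{proof}
Suppose not, and let $f_{w_n}\to F$. We write $\approx$ between two sequences whose difference tends to $0$ in $L^1(X,\nu)$. This relation is preserved by $\Lambda$. If $g\in\Gamma$ and $u_n=gw_n$, then:
\[
\norm{f_{u_n}+Jf_{u_n}}_1=\lvert\ang{f_{u_n}+Jf_{u_n},f_1}\rvert\longrightarrow0.
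\]
So $f_{agw_nb}\approx-f_{aw_n^{-1}g^{-1}b}$ for all $a,b,g\in\Gamma$. Comparing this with the case $g=1$, we obtain $f_{agw_nb}\approx f_{aw_ng^{-1}b}$. Hence for all $a,b,g,h\in\Gamma$:
\[
f_{aghw_nb}\approx f_{agw_nh^{-1}b}\approx f_{aw_ng^{-1}h^{-1}b}\approx f_{ahgw_nb}.
\]
Choose $g$ and $h$ such that $c=(hg)^{-1}gh\neq1$. Then $f_{c^kw_nb}\approx f_{w_nb}$ for all $k\in\Z$ and $b\in\Gamma$. Since $c$ has finite order, applying~\eqref{eq:nonconst} to the elements $w\mapsto x(ww_nb)$ of $X$ shows that $f_{w_nb}\approx0$ for all $b\in\Gamma$. So for every finite subset of $\Gamma$, there exist $n$ and $x\in X$ such that the element $b\mapsto x(w_nb)$ of $X$ vanishes on this subset. As $X$ is closed, this contradicts~(S3).
\end{proof}

Let $\nu'=\int\nu_q'\,dq$ be a $J$-invariant stationary measure on $Y$. The translates of the set $\{F\in Y\mid F+JF\ne0\}$ cover $Y$ by Lemma~\ref{lem:nonzero}, so this set has positive measure. Choose a Borel function $t\colon X\times Y\to[-1,1]$ such that $t(\cdot,F)$ represents $F$ for all $F\in Y$. It may be obtained, for example, as the upper limit of the conditional expectations of $F$ along a generating sequence of finite partitions of $X$. We have $t(\gamma x,\gamma F)=t(x,F)$ for all $\gamma\in\Lambda$.

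Let $T\colon L^2(Y,\nu')\to L^2(X,\nu)$ be the Hilbert--Schmidt operator with kernel $t$, and let $Q=TT^*$. If $J\psi=\psi$, then:
\[
Q\psi=\int\ang{F,\psi}\,F\,d\nu'(F)=\frac14\int\ang{F+JF,\psi}\,(F+JF)\,d\nu'(F).
\]
By~\eqref{eq:cone}, we see that $Q(\mathcal C)\subset\mathcal C$ and that $\ang{Qf_1,f_1}=\frac14\int\norm{F+JF}_1^2\,d\nu'>0$. Let $\mu>0$ be the largest eigenvalue of $Q$ whose eigenspace is not orthogonal to $f_1$, and let $\Pi$ be the orthogonal projection onto this eigenspace. Then:
\[
\Phi=\Pi f_1=\lim_{n\to\infty}\mu^{-n}Q^nf_1
\]
is a non-zero element of $\mathcal C$. It is bounded, because $t$ is bounded. Choose positive numbers $c_g$, where $g\in\Gamma$, whose sum is finite, and set:
\[
\Phi^*=\sum_{g\in\Gamma}c_g\,(g,g)\Phi\quad\text{and}\quad e=\sgn\Phi^*.
\]

\begin{lem}\label{lem:e}
The function $e$ is non zero, is invariant under $(g,g)$ for all $g\in\Gamma$, and coincides with $f_1$ wherever it is non zero. Further, $\Pi e=\Phi$.
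\end{lem}

\begin{proof}
The element $(g,g)$ fixes $f_1$ and commutes with $J$. So every term of the sum that defines $\Phi^*$ belongs to $\mathcal C$, and there is no cancellation. This proves the first sentence, and shows that $e$ and $e'=f_1-e$ belong to $\mathcal C$, and that $\ang{e',\Phi}=0$.

The sequences $\mu^{-n}Q^ne$ and $\mu^{-n}Q^ne'$ lie in $\mathcal C$ and their sum converges, so they are bounded. They therefore converge to $\Pi e$ and $\Pi e'$ respectively. In particular $\Pi e\in\mathcal C$, and:
\[
\norm{\Pi e'}_2^2=\ang{e',\Pi e'}=\ang{e',\Phi}-\ang{e',\Pi e}\le0.
\]
Thus $\Pi e'=0$ and $\Pi e=\Phi$.
\end{proof}

\section{A finite-dimensional bundle over the boundary}\label{sec:bundle}

In this section, we show that $\Phi^*$ is a section of a finite-dimensional bundle over $P$, and that the structure of this bundle splits according to the two factors of $\Lambda$.

\subsection{Admissible fields}

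For $p,q\in P$, let $H_p=L^2(X,\nu_p)$ and $H_q'=L^2(Y,\nu_q')$. Each $\gamma\in\Lambda$ induces isometries $H_p\to H_{\gamma p}$ and $H_q'\to H'_{\gamma q}$. We regard $L^2(X,\nu)$ as a subspace of the direct integral $L^2(\widetilde\nu)$ of the $H_p$, and we write $\psi(p)\in H_p$ for the section defined by a function $\psi$. We do the same for $Y$. The kernel $t$ defines compact operators $T(p,q)\colon H_q'\to H_p$ satisfying $T(\gamma p,\gamma q)=\gamma T(p,q)\gamma^{-1}$. If we extend $T$, $Q$ and $\Pi$ by zero to the direct integrals, then $(T\phi)(p)=\int T(p,q)\phi(q)\,dq$, and we still have $Q=TT^*$.

By Lemma~\ref{lem:erg}(a) applied to $\Lambda$, the operator $A_p=(T(p,q)T(p,q)^*)^{1/2}$ does not depend on $q$, and $A_q'=(T(p,q)^*T(p,q))^{1/2}$ does not depend on $p$. The polar decomposition of $T(p,q)$ is thus of the form:
\[
T(p,q)=A_p\,U(p,q)=U(p,q)\,A_q',
\]
where $U(p,q)$ is an isometry from $(\ker A_q')^\perp$ onto $(\ker A_p)^\perp$, and $U(\gamma p,\gamma q)=\gamma U(p,q)\gamma^{-1}$.

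We shall say that a measurable field $\mathcal V=(V_p)$ of finite-dimensional subspaces $V_p\subset(\ker A_p)^\perp$ is \emph{admissible} if $A_pV_p=V_p$ and $\gamma V_p=V_{\gamma p}$ for all $\gamma\in\Lambda$. In this case, the subspace $V_q'=U(p,q)^{-1}V_p$ does not depend on $p$, by Lemma~\ref{lem:erg}(a). So the dimension of $V_p$ is constant, and we call it the \emph{rank} of $\mathcal V$. If $\pr_{\mathcal V}$ and $\pr_{\mathcal V'}$ denote the fibrewise orthogonal projections onto the $V_p$ and the $V'_q$, then $\pr_{\mathcal V}T=T\pr_{\mathcal V'}$. Consequently $\pr_{\mathcal V}$ commutes with $Q$ and with $\Pi$.

The sums of the eigenspaces of the $A_p$ whose eigenvalues are at least $\sqrt\mu/2$ form an admissible field. The norm of $Q$ on the orthogonal complement of this field is at most $\mu/4$, so $\Phi$ is one of its sections. \emph{We fix an admissible field $\mathcal V$ of least possible rank of which $\Phi$ is a section.} The translates of $\Phi$, and hence $\Phi^*$, are also sections of $\mathcal V$. Moreover, there is an integrable section $\phi$ of $(V_q')$ such that:
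\begin{equation}\label{eq:rep}
\Phi^*(p)=\int U(p,q)\,\phi(q)\,dq.
\end{equation}
To see this, note that $\Phi$ has such an expression, with $\phi(q)=\mu^{-1}A_q'(T^*\Phi)(q)$. By equivariance and a change of variables, each translate of $\Phi$ has one too, with a section of the same $L^1$-norm. We then sum these expressions.

Let $(\psi_i(p))_i$ be a measurable orthonormal basis of $V_p$, and for $x\in X$ let $v(p,x)=\sum_i\psi_i(p)(x)\,\psi_i(p)\in V_p$. Then $\psi(x)=\ang{\psi,v(p,x)}$ for all $\psi\in V_p$, the orthogonal projection of $\psi\in H_p$ onto $V_p$ is $\int\psi(x)v(p,x)\,d\nu_p(x)$, and $v(\gamma p,\gamma x)=\gamma v(p,x)$. Let $\kappa_p$ be the image of $\nu_p$ under $v(p,\cdot)$. Applying Lemma~\ref{lem:erg}(a) with the Prokhorov metric, we see that:
\begin{equation}\label{eq:kappa}
\text{the measure $U(p,q)^{-1}\kappa_p$ on $V_q'$ does not depend on $p$.}
\end{equation}

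\subsection{Separation of the two variables}

From now on, $U(p,q)$ denotes the isometry $V'_q\to V_p$. If $p=(\xi,\eta)$ and $q=(\xi',\eta')$, we also write it as $U(\xi,\eta;\xi',\eta')$. Applying Lemma~\ref{lem:erg}(a) to the first and second factors of $\Lambda$ respectively, the remaining variables being fixed, we find that:
\begin{align}
&U(\xi,\eta;\xi',\eta')\,U(\xi,\eta_1;\xi',\eta')^{-1}\quad\text{does not depend on $\xi'$,}\label{eq:I}\\
&U(\xi,\eta;\xi',\eta')\,U(\xi_1,\eta;\xi',\eta')^{-1}\quad\text{does not depend on $\eta'$.}\label{eq:II}
\end{align}

We now choose base points $p_0=(\xi_0,\eta_0)$ and $q_0=(\xi_0',\eta_0')$. By Fubini's theorem, we may do this in such a way that each of the countably many identities obtained so far still holds almost everywhere when some of its variables are given their base values. Let $V=V_{p_0}$. We identify $V_q'$ with $V$ by means of $U(p_0,q)$, and then $V_p$ with $V'_{q_0}=V$ by means of $U(p,q_0)$. With these identifications:
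\begin{itemize}
\item $U(p,q)\in\mathrm O(V)$, and $U(p_0,q)=U(p,q_0)=1$.
\item the $A_p$ and the $A_q'$ become a single operator $A$ on $V$, and by~\eqref{eq:kappa}, the $\kappa_p$ become a single measure $\kappa$ on $V$.
\item the actions of $\Lambda$ on the $V_p$ and the $V_q'$ are given by cocycles $\alpha(\gamma,p)$ and $\alpha'(\gamma,q)$ with values in $\mathrm O(V)$.
\item the values of $U$ and of $\alpha$ commute with $A$ and preserve $\kappa$.
\end{itemize}
We define:
\[
L(\xi,\xi')=U(\xi,\eta_0;\xi',\eta_0')\quad\text{and}\quad R(\eta,\eta')=U(\xi_0,\eta;\xi_0',\eta').
\]

\begin{prop}\label{prop:split}\mbox{}
\begin{enumerate}[(a)]
\item $U(\xi,\eta;\xi',\eta')=L(\xi,\xi')R(\eta,\eta')=R(\eta,\eta')L(\xi,\xi')$.
\item The functions $\ell(g,\xi)=\alpha((g,1),p)$, $\ell'(g,\xi')=\alpha'((g,1),q)$, $r(g,\eta)=\alpha((1,g),p)$ and $r'(g,\eta')=\alpha'((1,g),q)$ depend only on the indicated variables, and:
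\begin{equation}\label{eq:equiv}
L(g\xi,g\xi')=\ell(g,\xi)L(\xi,\xi')\ell'(g,\xi')^{-1},\quad R(g\eta,g\eta')=r(g,\eta)R(\eta,\eta')r'(g,\eta')^{-1}.
\end{equation}
\item Let $K$ be the closed subgroup of $\mathrm O(V)$ generated by the essential values of $L$, $\ell$ and $\ell'$, and let $\mathcal A$ be the algebra of endomorphisms of $V$ that commute with $K$. Then $K$ preserves $\kappa$, and $\mathcal A$ contains $A$ and the essential values of $R$, $r$ and $r'$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) In~\eqref{eq:I}, take $\eta_1=\eta_0$ and compare with the value at $\xi'=\xi_0'$. Setting $\eta'=\eta_0'$ gives $U(\xi,\eta;\xi',\eta_0')=L(\xi,\xi')$, and setting $\xi=\xi_0$ gives $U(\xi_0,\eta;\xi',\eta')=R(\eta,\eta')$. In~\eqref{eq:II}, take $\xi_1=\xi_0$ and compare with the value at $\eta'=\eta_0'$. This gives:
\[
U(\xi,\eta;\xi',\eta')\,R(\eta,\eta')^{-1}=L(\xi,\xi')\,R(\eta,\eta_0')^{-1}=L(\xi,\xi').
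\]
So $U=LR$. Exchanging the r\^oles of the two factors yields $U=RL$.

(b) The equivariance of $U$ under $(g,1)$ may be written as:
\begin{equation}\label{eq:cocycle}
L(g\xi,g\xi')\,R(\eta,\eta')=\alpha((g,1),p)\,L(\xi,\xi')\,R(\eta,\eta')\,\alpha'((g,1),q)^{-1}.
\end{equation}
The factor $R$ is trivial if $\eta'=\eta_0'$ or $\eta=\eta_0$. The first substitution shows that $\alpha((g,1),p)$ does not depend on $\eta$, the second shows that $\alpha'((g,1),q)$ does not depend on $\eta'$, and we obtain the first relation of~\eqref{eq:equiv}. The argument for $(1,g)$ is the same.

(c) Comparing~\eqref{eq:equiv} and~\eqref{eq:cocycle}, we see that $R$ commutes with $\ell'$. It also commutes with $L$ by part~(a), and so with $\ell$ by~\eqref{eq:equiv}. By symmetry, $r$ commutes with $L$. Since $(g,1)$ and $(1,h)$ commute, $r(h,\eta)$ commutes with $\ell(g,\xi)$. The remaining assertions follow from~\eqref{eq:equiv}, which expresses $\ell'$ in terms of $L$ and $\ell$, and $r'$ in terms of $R$ and $r$.
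\end{proof}

\subsection{The projection of the function $e$}

Let $\sigma(p)\in V$ be the orthogonal projection of $e(p)$ onto $V_p$. We first show that $\sigma$ determines $L$.

\begin{prop}\label{prop:tau}
There is a measurable map $\tau\colon B\to V$ such that $\sigma(\xi,\eta)=L(\xi,\eta)\tau(\eta)$ and $\mathcal A\,\tau(\eta)=V$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:e}, we have $\sigma(g\xi,g\eta)=\ell(g,\xi)r(g,\eta)\sigma(\xi,\eta)$. So by Proposition~\ref{prop:split}, the function $\tau(\xi,\eta)=L(\xi,\eta)^{-1}\sigma(\xi,\eta)$ satisfies:
\[
\tau(g\xi,g\eta)=\ell'(g,\eta)\,r(g,\eta)\,\tau(\xi,\eta).
\]
By Lemma~\ref{lem:erg}(a), it depends only on $\eta$. In the same way, $R(\eta,\xi)^{-1}\sigma(\xi,\eta)$ depends only on $\xi$.

Since $R(\eta,\xi)$ is a unit of $\mathcal A$, the subspace $W_p=\mathcal A\,\sigma(p)$ also depends only on $\xi$. It is invariant under $A$ and under the values of $r$, so the field $\mathcal W=(W_p)$ is equivariant under the elements $(1,g)$. It is equivariant under the elements $(g,g)$ by the relation satisfied by $\sigma$. Hence $\mathcal W$ is admissible. As $\sigma(p)\in W_p\subset V_p$, we have $\pr_{\mathcal W}e=\pr_{\mathcal V}e$, and Lemma~\ref{lem:e} gives:
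\[
\Phi=\pr_{\mathcal V}\Pi e=\Pi\pr_{\mathcal V}e=\Pi\pr_{\mathcal W}e=\pr_{\mathcal W}\Phi.
\]
By the minimality of $\mathcal V$, we conclude that $V=W_p=L(\xi,\eta)\,\mathcal A\,\tau(\eta)$.
\end{proof}

We now show that $\sigma$ is a continuous function of $\Phi^*$. For $u\in V$, let:
\[
S(u)=\int\sgn\ang{u,v}\;v\,d\kappa(v)\quad\text{and}\quad z(u)=\kappa(u^\perp).
\]
Since $e=\sgn\Phi^*$, we have $\sigma(p)=S(\Phi^*(p))$.

\begin{prop}\label{prop:cont}
There is a $K$-invariant, locally closed subset $\Omega$ of $V$ such that $\Phi^*(p)\in\Omega$ for almost all $p$, and such that the restriction of $S$ to $\Omega$ is continuous.
\end{prop}

\begin{proof}
The number $z(\Phi^*(p))=\nu_p(\{e=0\})$ is invariant under the diagonal action of $\Gamma$ on $P$. By Lemma~\ref{lem:erg}(a), it is equal to a constant $z_0$. Let $\Omega=z^{-1}(z_0)$, which is $K$-invariant.

Let $K_\kappa$ be the stabiliser of $\kappa$ in $\mathrm O(V)$, which is a compact Lie group. The $K_\kappa$-orbit of $v(p,x)$ is a $\Lambda$-invariant function on $P\times X$. So by Lemma~\ref{lem:two}, $\kappa$ is a convex combination of the invariant measures on at most two orbits. These orbits are real-analytic manifolds with finitely many components. On each component, a linear form either vanishes identically or is non zero almost everywhere. Therefore $z$ takes only finitely many values. As $z$ is upper semicontinuous, $\Omega$ is locally closed.

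Finally, let $u_n\to u$ in $\Omega$. Then $\sgn\ang{u_n,\cdot}$ converges to $\sgn\ang{u,\cdot}$ pointwise outside $u^\perp$. Since $\kappa(u_n^\perp)=\kappa(u^\perp)$, the convergence also holds in $L^2(\kappa)$. The identity map of $V$ is square integrable with respect to $\kappa$, so $S(u_n)\to S(u)$.
\end{proof}

\section{Finiteness of periodic groups that admit a sign system}\label{sec:finite}

In this section, we use the periodicity of $\Gamma$ to show that $L$ is trivial up to a change of coordinates, and we then prove Theorem~\ref{th:sign}.

Let $L_\xi=L(\xi,\cdot)$ and $R_\eta=R(\eta,\cdot)$. We regard them as elements of the separable metric space $\mathcal L$ of measurable maps $B\to\mathrm O(V)$, equipped with the $L^1$-distance associated to the operator norm. By~\eqref{eq:rep} and Proposition~\ref{prop:split}(a), we have:
\begin{equation}\label{eq:Psi}
\Phi^*(\xi,\eta)=\Psi(L_\xi,R_\eta),\quad\text{where}\quad\Psi(a,b)=\iint a(\xi')\,b(\eta')\,\phi(\xi',\eta')\,d\beta(\xi')\,d\beta(\eta').
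\end{equation}
Since $\phi$ is integrable, $\Psi$ is uniformly continuous on $\mathcal L\times\mathcal L$. Further, $\Psi(ka,b)=k\Psi(a,b)$ for all $k\in K$. We define a separable pseudo-metric on $B$ by:
\[
d(\xi,\xi')=\min_{k\in K}\int\norm{L(\xi,\eta)-kL(\xi',\eta)}\,d\beta(\eta).
\]
It follows from~\eqref{eq:equiv} that for all $g\in\Gamma$:
\begin{equation}\label{eq:d}
d(g\xi,g\xi')=\min_{k\in K}\int\norm{L(\xi,\eta)-kL(\xi',\eta)}\,d(g^{-1}\beta)(\eta).
\end{equation}

\begin{prop}\label{prop:trivial}
The function $d$ vanishes almost everywhere on $B\times B$.
\end{prop}

\begin{proof}
For $(\xi_1,\eta_1)\in P$ and $\rho>0$, let:
\[
D_\rho=\{\xi\in B\mid d(\xi,\xi_1)<\rho\}\quad\text{and}\quad E_\rho=\{\eta\in B\mid\norm{R_\eta-R_{\eta_1}}_1<\rho\}.
\]
By separability and Proposition~\ref{prop:cont}, we may choose $(\xi_1,\eta_1)$ such that all of these sets have positive measure, and such that $u_1=\Psi(L_{\xi_1},R_{\eta_1})$ belongs to $\Omega$. The compact subset $Ku_1$ of $\Omega$ has a neighbourhood $O$ in $V$ for which $O\cap\Omega$ is compact. So $S$ is uniformly continuous on $O\cap\Omega$. Fix $\rho>0$ such that $\Psi(L_\xi,R_\eta)\in O$ for all $(\xi,\eta)\in D_\rho\times E_\rho$, and let $D=D_\rho$. Let $0<\varepsilon<\min(\rho/8,\beta(D))$.

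We claim that there is a set $E\subset B$ of positive measure such that:
\begin{equation}\label{eq:unif}
\norm{L(\xi,\eta)-L(\xi,\eta')}\le\varepsilon\quad\text{for almost all $(\xi,\eta,\eta')\in D\times E\times E$.}
\end{equation}
An element $b$ of the linear span of $K$ commutes with $\mathcal A$. So by Proposition~\ref{prop:tau}, if $b\tau(\eta)=0$ then $b=0$. Hence there exist $M>0$ and a subset of $E_\rho$ of positive measure on which $\norm{b}\le M\lvert b\tau(\eta)\rvert$ for all such $b$. By separability, this subset has a subset $E$ of positive measure on which the oscillations of $\tau(\eta)$ and of $R_\eta$ are as small as we please. Now $\sigma(\xi,\eta)=S(\Psi(L_\xi,R_\eta))$, where $\Psi$ is uniformly continuous, and $S$ is uniformly continuous on $O\cap\Omega$. We may thus choose $E$ such that for almost all $(\xi,\eta,\eta')\in D\times E\times E$:
\[
\lvert\tau(\eta)-\tau(\eta')\rvert\le\frac{\varepsilon}{2M}\quad\text{and}\quad\lvert\sigma(\xi,\eta)-\sigma(\xi,\eta')\rvert\le\frac{\varepsilon}{2M}.
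\]
The claim then follows from the identity:
\[
\bigl(L(\xi,\eta)-L(\xi,\eta')\bigr)\tau(\eta)=\sigma(\xi,\eta)-\sigma(\xi,\eta')+L(\xi,\eta')\bigl(\tau(\eta')-\tau(\eta)\bigr).
\]

By Lemma~\ref{lem:erg}(b), there exists $g\in\Gamma$ such that $g\beta(D_{\rho/2})>1-\varepsilon$ and $g^{-1}\beta(E)>1-\varepsilon$. For $\xi,\xi'\in D$, take $k=L(\xi,\eta')L(\xi',\eta')^{-1}$ in~\eqref{eq:d}, where $\eta'$ is a typical point of $E$. The integrand is at most $2\varepsilon$ on $E$ by~\eqref{eq:unif}, and is at most $2$ elsewhere. Therefore:
\begin{equation}\label{eq:small}
d\le4\varepsilon\quad\text{almost everywhere on $gD\times gD$.}
\end{equation}
Since $\beta(g^{-1}D_{\rho/2})+\beta(D)>1$, the set $gD\cap D_{\rho/2}$ has positive measure. As $4\varepsilon<\rho/2$, it follows from~\eqref{eq:small} and the triangle inequality that $gD\subset D$. But $g$ has finite order, so $gD=D$. Hence $d\le4\varepsilon$ almost everywhere on $D\times D$.

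The set $D$ does not depend on $\varepsilon$, so $d$ vanishes almost everywhere on $D\times D$. The zero set of $d$ is $\Gamma$-invariant by~\eqref{eq:d}, and the result follows from Lemma~\ref{lem:erg}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sign}]
By Proposition~\ref{prop:trivial}, there are measurable maps $k,b\colon B\to K$ such that $L(\xi,\eta)=k(\xi)b(\eta)$. Substituting this into~\eqref{eq:equiv}, we obtain:
\[
k(g\xi)^{-1}\,\ell(g,\xi)\,k(\xi)=b(g\eta)\,\ell'(g,\eta)\,b(\eta)^{-1}.
\]
Both sides are thus equal to a constant $\theta(g)$. Since $\ell$ is a cocycle, $\theta\colon\Gamma\to\mathrm O(V)$ is a homomorphism. By Schur's theorem, its kernel $N$ has finite index in $\Gamma$.

By~\eqref{eq:Psi}, we have $\Phi^*(\xi,\eta)=k(\xi)\Psi(b,R_\eta)$. If $c\in N$, then $k(c\xi)=\ell(c,\xi)k(\xi)$, and so $\Phi^*(c\xi,\eta)=\ell(c,\xi)\Phi^*(\xi,\eta)$. This means that the function $\Phi^*$ on $X$ is invariant under $(c,1)$. The same is then true of $e$. By Lemma~\ref{lem:e}, a typical point $x$ of the set $\{e\neq0\}$ satisfies:
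\[
x(c)=f_1((c^{-1},1)x)=e((c^{-1},1)x)=e(x)=x(1)\neq0\quad\text{for all $c\in N$.}
\]
It follows from~\eqref{eq:nonconst} that $N$ is trivial. Hence $\Gamma$ is finite.
\end{proof}

\section{Periodic groups of homeomorphisms of $\St$ and of non-orientable surfaces}\label{sec:surfaces}

We now combine Proposition~\ref{prop:dalembert} and Theorem~\ref{th:sign} to prove the remaining results of Section~\ref{sec:intro}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $G_+$ be the orientation-preserving subgroup of $G$. Let $\Gamma\subset\mathcal G_+$ and $\Gamma_-\subset\mathcal G_-$ be the preimages of $G_+$ and of $G\setminus G_+$ respectively. Then $\Gamma\cup\Gamma_-$ is a periodic group, $\Gamma$ is finitely generated, and $\Gamma_-$ is non empty. For $v\in\Gamma_-$, define $x_v\in\{-1,0,1\}^\Gamma$ by $x_v(w)=s(vw)$, and let $X$ be the closure of the set of the $x_v$. By~\eqref{eq:s} and~\eqref{eq:sinv}, we have $(g,h)x_v=x_{hvg^{-1}}$ and $Jx_v=x_{v^{-1}}$. So $X$ is invariant under $\Lambda$ and $J$.

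Let $\chi$ be the function of Section~\ref{sec:top}. Condition~(S1) holds for the $x_v$ by Proposition~\ref{prop:dalembert}, and hence for every element of $X$. A non-trivial element of $\Gamma$ is conjugate to a quaternion $\omega\ne1$ of finite order. The distinct powers of $\omega$ sum to zero, so one of them has negative real part. This proves~(S2).

If~(S3) holds, then $\Gamma$ is finite by Theorem~\ref{th:sign}, and so is $G$. Suppose then that the zero function belongs to $X$. Given $g,h\in\Gamma$, there exists $v\in\Gamma_-$ such that $s$ vanishes at $v$, $vg$, $vh$ and $vgh$. By~\eqref{eq:sinv}, the images of these four elements in $G$ are involutions. So conjugation by the image of $v$ inverts the images of $g$, $h$ and $gh$, which implies that the images of $g$ and $h$ commute. Thus $G_+$ is Abelian. Being finitely generated and periodic, it is finite, and so is $G$.
\end{proof}

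\begin{proof}[Proof of Corollary~\ref{cor:rp2}]
(a) Let $G$ be a finitely generated periodic subgroup of $\Homeo(\rp)$. The lifts of its elements to $\St$ form a finitely generated periodic group that contains $\iota$. This group is finite by Theorem~\ref{th:main}, and is therefore conjugate to a subgroup of $\mathrm O(3)$. The only involution of $\mathrm O(3)$ without fixed points on $\St$ is $\iota$. So the conjugating map commutes with $\iota$, and descends to $\rp$.

(b) Let $G$ be an infinite periodic subgroup of $\Homeo(\rp)$. By part~(a), every finite subset of $G$ lies in a finite subgroup of order greater than $60$, and such a subgroup is cyclic or dihedral. In this subgroup, the elements of order at least $3$ generate a cyclic subgroup of index at most $2$, and every element outside the cyclic subgroup is an involution that inverts it. It follows that the elements of $G$ of order at least $3$ generate a locally cyclic subgroup $G_1$ of index at most $2$, and that every element of $G\setminus G_1$ is an involution that inverts $G_1$. Since a periodic locally cyclic group embeds in $\mathbb Q/\Z$, the result follows.
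\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonor}]
Collapsing each boundary component to a point embeds $\Homeo(M)$ in the homeomorphism group of a closed non-orientable surface. So we may suppose that $M$ is closed. By Theorem~\ref{th:hyp} and Corollary~\ref{cor:rp2}, it remains to consider the Klein bottle $M=\R^2/\Delta$, where $\Delta$ is generated by $a(x,y)=(x+1,y)$ and $b(x,y)=(-x,y+1)$.

Let $G$ be a finitely generated periodic subgroup of $\Homeo(M)$. The outer automorphism group of $\Delta$ is finite. Passing to a subgroup of finite index, we may thus suppose that every $g\in G$ has a lift to $\R^2$ that commutes with $\Delta$. This lift is unique up to the centre $\ang{b^2}$ of $\Delta$. It therefore induces a well-defined homeomorphism of the open M\"obius band $\R^2/\ang{b}$ that covers $g$. We obtain a faithful action of $G$ on this band, and hence on its one-point compactification, which is $\rp$. So $G$ is finite by Corollary~\ref{cor:rp2}.
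\end{proof}

\begin{rem}
By Theorem~\ref{th:main}, if $G$ is an infinite, finitely generated periodic subgroup of $\Homeo(\St)$, then $G$ preserves orientation, and is not normalised by any orientation-reversing homeomorphism of finite order. Our method does not decide whether such a group exists, since the sign system is built from the orientation-reversing elements.
\end{rem}

\end{document}
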